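\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Hom}{\operatorname{Hom}}

\title{The five halves theorem for continuous involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Boardman's five halves theorem holds for all continuous involutions, on manifolds and on mod $2$ Poincar\'e duality spaces. We also give a sharp analogue for odd primes, and show that continuous actions of $(\Z/2)^r$ have smooth models with the same Stiefel--Whitney numbers.
\end{abstract}


\maketitle

\section{Introduction}

Conner and Floyd \cite[(27.1)]{CF} discovered that a smooth involution on a nonbounding manifold of large dimension has a fixed point set of large dimension. The best possible estimate is due to Boardman \cite{Bo}.

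\begin{thm}[Boardman] \label{board}
Let $M$ be a closed smooth $n$-manifold which does not bound in the unoriented sense. Then the fixed point set of every smooth involution on $M$ has dimension at least $2n/5$.
\end{thm}

Kosniowski and Stong \cite{KS1,KS2} derived this from a formula for the Stiefel--Whitney numbers of $M$ in terms of the fixed point set and its normal bundle, and extended their method to actions of $(\Z/2)^r$. Haution \cite{Ha} obtained corresponding bounds for diagonalizable $p$-groups acting on smooth projective varieties.

Theorem \ref{board} makes sense for continuous involutions, and its hypothesis depends only on the cohomology of $M$ as an algebra over the Steenrod algebra. This raises the question whether it is a theorem of Smith theory. The proofs just mentioned all use the normal bundle of the fixed point set. For a continuous involution this set need not be a manifold, and it may be wildly embedded.

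Some parts of the smooth theory are known to survive. The fixed components satisfy Poincar\'e duality mod $2$ \cite{CS,Br2} and have equivariant Euler classes \cite[Section 5.3]{AP}. If $M$ has odd Euler characteristic, a theorem of Bredon \cite[VII.7.4]{Br1} gives a fixed component of dimension at least $n/2$. Other fixed point theorems have been extended to Poincar\'e spaces in \cite{HKK}. But for general nonbounding $M$, not even the qualitative statement of Conner and Floyd was, to our knowledge, available for continuous involutions.

We show that Theorem \ref{board} holds, with the same constant, without any regularity assumption on the involution. The main point is that the Euler class of a fixed component generates an ideal which is stable under the Steenrod algebra. This forces it to behave, in all calculations with characteristic numbers, like the Euler class of an equivariant vector bundle. The argument applies to every elementary abelian $p$-group.

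\section{Main results}

Let $p$ be a prime and let $G=(\Z/p)^r$, $r\geq1$. All actions are merely continuous unless they are called smooth. We write $H^*$ for \v{C}ech cohomology with coefficients in $\Fp$. Put $d=1$ if $p=2$ and $d=2$ if $p$ is odd. The total reduced power is $P=\sum P^i$, where $P^i=Sq^i$ if $p=2$, and $\mathcal P$ is the algebra generated by the $P^i$.

\begin{defn}
A compact connected subset $X$ of a Euclidean space is an {\em $\Fp$-Poincar\'e space of formal dimension $n$} if $H^*(X)$ is finite dimensional, vanishes above degree $n$, and is equipped with an isomorphism $\int_X:H^n(X)\to\Fp$ for which $(a,b)\mapsto\int_Xab$ is a perfect pairing. We extend $\int_X$ by zero to the other degrees.
\end{defn}

Closed connected topological manifolds (oriented, if $p$ is odd) are examples. The formal dimension never exceeds the covering dimension. If $G$ acts on an $\Fp$-Poincar\'e space $X$, then $X^G$ has finitely many components, and each of them is an $\Fp$-Poincar\'e space. This is the theorem of Chang--Skjelbred and Bredon \cite{CS,Br2}; see also \cite[Section 5.2]{AP}.

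As in \cite{Ad}, characteristic classes are defined by duality. Since $P$ is an automorphism of $H^*(X)$, there is a unique class $q(X)=1+q_1(X)+q_2(X)+\cdots$, with $q_i(X)$ of degree $d(p-1)i$, such that
\begin{equation} \label{wu}
 \int_X P(a)\,q(X)=\int_X a \qquad \text{for all } a\in H^*(X).
\end{equation}
For a smooth manifold, $q(X)$ is the total Stiefel--Whitney class of the stable normal bundle if $p=2$. If $p$ is odd it is $\prod(1+z_l^{p-1})$, where the $z_l^2$ are the Pontryagin roots of that bundle.

For a partition $\omega=(\omega_1,\dots,\omega_h)$, let $s_\omega\in\Fp[q_1,q_2,\dots]$ express the monomial symmetric function of type $\omega$ in terms of the elementary ones. The numbers
\[
 s_\omega[X]=\int_X s_\omega(q(X)), \qquad d(p-1)\textstyle\sum_l\omega_l=n,
\]
are the {\em Wu numbers} of $X$, or its {\em Stiefel--Whitney numbers} if $p=2$.

\begin{thm} \label{bound}
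Let $G=(\Z/p)^r$ act on an $\Fp$-Poincar\'e space $X$. If $s_\omega[X]\neq0$, then $X^G$ has a component of formal dimension at least
\[
 d\,\sum_l\left\lfloor\frac{(p-1)\,\omega_l}{p^r}\right\rfloor .
\]
\end{thm}

This extends to continuous actions the bound of Kosniowski and Stong and, for Wu numbers and elementary abelian groups, that of Haution. If $r=1$, the partition can be eliminated from the statement.

\begin{thm} \label{five}
Let $\Z/p$ act on an $\Fp$-Poincar\'e space $X$ of formal dimension $n$ with a nonzero Wu number. Then the fixed point set has a component of formal dimension $f$, where
\[
 n\leq\tfrac52\,f \quad\text{if } p=2, \qquad\qquad n\leq 2(p-1)\,f \quad\text{if $p$ is odd}.
\]
Both constants are best possible.
\end{thm}

A closed smooth manifold bounds if and only if its Stiefel--Whitney numbers vanish \cite{Th}. Moreover, two components which are interchanged by an involution have equal Stiefel--Whitney numbers. Hence Theorem \ref{five} answers the question of the introduction.

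\begin{cor}
The fixed point set of every continuous involution on a nonbounding closed smooth $n$-manifold has covering dimension at least $2n/5$.
\end{cor}

For a topological manifold which is not smoothable, our results concern its Stiefel--Whitney numbers. We make no assertion about its other bordism invariants.

At the prime $2$ we can transfer every relation between the dimensions and the Stiefel--Whitney numbers of a manifold and of its fixed point set from smooth to continuous actions.

\begin{thm} \label{model}
Let $G=(\Z/2)^r$ act on an $\F_2$-Poincar\'e space $X$ of formal dimension $n$. Let $F_j$ be the components of $X^G$ and $f_j$ their formal dimensions. Then there is a closed smooth $n$-manifold $M$ with a smooth $G$-action such that
\begin{itemize}
 \item $M$ and $X$ have the same Stiefel--Whitney numbers;
 \item $M^G=\coprod_jF_j'$, where $F_j'$ is a closed $f_j$-manifold (possibly empty or disconnected) with the same Stiefel--Whitney numbers as $F_j$.
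\end{itemize}
\end{thm}

The proofs use Lannes' functor $T$. In the last section we replace it by a short calculation for $G=\Z/p$, so that Theorem \ref{five} has an elementary proof.

\section{Euler classes and localization} \label{euler}

Let $G$ act on an $\Fp$-Poincar\'e space $X$ of formal dimension $n$, and let $F=X^G$ have components $F_j$ of formal dimensions $f_j$. Put
\[
 R=H^*(BG), \qquad S=\Fp[t_1,\dots,t_r], \qquad \deg t_i=d.
\]
Thus $R=S$ if $p=2$, and $R$ is the tensor product of $S$ with an exterior algebra if $p$ is odd. Let $K_j\subset H^*(F_j)$ be the subalgebra formed by the degrees divisible by $d$. We extend $\int_{F_j}$ linearly over $R$ and its localizations.

\begin{thm} \label{local}
There are a product $\sigma\in S$ of nonzero linear forms and classes $e_j\in K_j\otimes S$ of degree $n-f_j$ with the following properties.
\begin{enumerate}
 \item The class $e_j$ is invertible in $K_j\otimes S[\sigma^{-1}]$.
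 \item We have $P(e_j)=\nu_je_j$ for a unique $\nu_j\in K_j\otimes S$.
 \item For every homogeneous $g\in\Fp[q_1,q_2,\dots]$, the sum
 \[
  I(g)=\sum_j\int_{F_j}\frac{g\big(q(F_j)/\nu_j\big)}{e_j}
 \]
 lies in $S$. It is zero if $\deg g<n$ and equals $\int_Xg(q(X))$ if $\deg g=n$.
\end{enumerate}
\end{thm}

Euler classes and an integration formula for Poincar\'e spaces can be found in \cite[Section 5.3]{AP}. We construct them from finite approximations to the Borel construction, where the Steenrod operations are easy to follow.

Let $\phi:Y\to Z$ be a map from a finite disjoint union of $\Fp$-Poincar\'e spaces to an $\Fp$-Poincar\'e space. Its Gysin map is defined by $\int_Z\phi_!(b)\,a=\int_Yb\,\phi^*a$. It satisfies $\phi_!(b\,\phi^*a)=\phi_!(b)\,a$ and the usual Riemann--Roch formula
\begin{equation} \label{rr}
 P(\phi_!b)=\phi_!\big(P(b)\,q(Y)/\phi^*q(Z)\big).
\end{equation}
Indeed, two applications of \eqref{wu} give
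\[
 \int_ZP(\phi_!b)\,q(Z)\,P(a)=\int_Yb\,\phi^*a=\int_YP(b)\,q(Y)\,\phi^*P(a),
\]
and $P(a)$ is an arbitrary element of $H^*(Z)$.

For a large odd $N$, let $G$ act freely on $(S^N)^r$ in the standard way. The quotient $B$ is a closed $\Fp$-oriented manifold, and $H^*(B)=R$ in degrees less than $N$. Consider the bundle
\[
 X\stackrel{\kappa}{\longrightarrow}X_N=(S^N)^r\times_GX\stackrel{\pi}{\longrightarrow}B .
\]
The $p$-group $G$ acts trivially on $H^n(X)$. So the top row of the Leray spectral sequence gives a map $\pi_!:H^*(X_N)\to H^{*-n}(B)$ of right $H^*(B)$-modules. It is compatible with changing $N$, and $\pi_!a=\int_X\kappa^*a$ for $a$ of degree $n$.

\begin{lem} \label{total}
The space $X_N$ is an $\Fp$-Poincar\'e space with $\int_{X_N}=\int_B\pi_!$, and $\kappa^*q(X_N)=q(X)$.
\end{lem}

\begin{proof}
By Poincar\'e duality on $B$ with local coefficients, the $E_2$-term has a perfect pairing into bidegree $(rN,n)$. No differential enters or leaves this bidegree. Being a derivation, each differential is therefore adjoint to itself up to sign, and the pairing remains perfect on the next page. It is then perfect on $E_\infty$, and hence on $H^*(X_N)$.

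Choose a closed disc $D\subset B$ around the base point, and let $\tau$ be the composition
\[
 H^*(X)\cong H^{*+rN}\big((D,\partial D)\times X\big)\to H^{*+rN}(X_N).
\]
It commutes with $P$, it is a map of $H^*(X_N)$-modules, and $\int_{X_N}\tau b=\int_Xb$ for a suitable orientation of $D$. Thus
\[
 \int_XP(b)\,\kappa^*q(X_N)=\int_{X_N}P(\tau b)\,q(X_N)=\int_{X_N}\tau b=\int_Xb
\]
for all $b$. This is the equation which defines $q(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $X\subset\R^m$. The map $x\mapsto\sum_{h\in G}(h^{-1}x)\otimes h$ from $X$ to $\R^m\otimes\R[G]$ is equivariant. Projecting to the orthogonal complement $V$ of the invariants, we get an equivariant map $X\to V$ with zero set $F$. The Euler class $\sigma\in S$ of $V$ is a product of nonzero linear forms, and it vanishes on $X_N-F\times B$. So it annihilates
\[
 H_c^*(X_N-F\times B)=H^*(X_N,F\times B).
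\]
Write $i:F\times B\to X_N$ for the inclusion. It follows that $\sigma$ annihilates the kernel and cokernel of $i^*$ and, by duality, those of $i_!$.

The degrees of the classes in the rest of the proof are bounded in terms of the action and of $g$. We take $N$ larger than all these degrees. We may then identify $H^*(F\times B)$ with $H^*(F)\otimes R$, where $\sigma$ is not a zero divisor.

Let $1_j$ be the unit of $H^*(F_j)$ and put $e_j=i^*i_!(1_j)$. Given $b\in H^*(F_j)\otimes R$, write $\sigma b=i^*a$. Then
\[
 \sigma\,i^*i_!(b)=i^*i_!(1_j\,i^*a)=e_j\,\sigma b,
\]
and so
\begin{equation} \label{self}
 i^*i_!(b)=e_jb .
\end{equation}
Taking $b=1_j$ shows that $e_j\in H^*(F_j)\otimes R$.

Next write $\sigma=i_!(\sum c_j)$ with homogeneous $c_j\in H^*(F_j)\otimes R$. By \eqref{self} we have $e_jc_j=\sigma1_j$. Thus $e_j$ becomes a unit when $\sigma$ is inverted. In particular it is not nilpotent, and its degree is divisible by $d$. The definition of $i_!$ and duality on $B$ give $\pi_!i_!=\sum_j\int_{F_j}$. Applying this to $\sum c_j\,i^*a$ and dividing by $\sigma$, we obtain
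\begin{equation} \label{integral}
 \pi_!a=\sum_j\int_{F_j}\frac{i^*a}{e_j}.
\end{equation}
Every element of $\sigma H^*(F_j)$ has the form $i^*a$. Hence \eqref{integral} determines $e_j$, which is consequently independent of $N$.

Put $\tilde q=q(X_N)/\pi^*q(B)$. Since $q(F_j\times B)=q(F_j)\,q(B)$, equations \eqref{rr} and \eqref{self} show that
\[
 P(e_j)=e_j\cdot q(F_j)/i^*\tilde q
\]
in a range of degrees which tends to infinity with $N$. As $P(e_j)$ is a finite sum and $e_j$ is not a zero divisor, this proves (2). It also shows that $\tilde q$ restricts to $q(F_j)/\nu_j$ in such a range. So \eqref{integral} gives $I(g)=\pi_!\,g(\tilde q)$. Now (3) follows, because $\kappa^*\tilde q=q(X)$ by Lemma \ref{total}.

So far we have worked over $R$. If $p$ is odd, we finally apply the ring map $R\to S$ which kills the exterior generators. It commutes with $P$, so all the formulas are preserved. The images of $e_j$ and $\nu_j$ lie in $K_j\otimes S$, since these classes are concentrated in even degrees.
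\end{proof}

\section{Formal normal bundles} \label{normal}

The class $\nu_j$ plays the role of the total equivariant Wu class of a normal bundle of $F_j$. We now split it according to the characters of $G$.

Let $z_1,\dots,z_k$ have degree $d$, with $P(z_l)=z_l+z_l^p$. The group $W=\Fp^\times\wr\Sigma_k$ acts on $\Fp[z]=\Fp[z_1,\dots,z_k]$, and
\[
 Q_k=\Fp[z]^W=\Fp[q_1,\dots,q_k], \qquad \sum_i q_i=\prod_l(1+z_l^{p-1}).
\]
For odd $p$ we regard $Q_k$, $K_j$ and $S$ as unstable algebras with trivial Bockstein. The following lemma is the familiar observation that the Wu formulas follow from the Adem relations (cf.~\cite{Hs}).

\begin{lem} \label{thom}
Let $A$ be an unstable algebra concentrated in degrees divisible by $d$. Let $AU$ be a free graded $A$-module on one generator $U$, with an action of $\mathcal P$ satisfying the Cartan formula. Write $P^iU=u_iU$, and assume that $u_i=0$ for $i>k$. Then the ring map
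\[
 \gamma:Q_k\to A, \qquad q_i\mapsto u_i,
\]
commutes with $\mathcal P$.
\end{lem}

\begin{proof}
We claim that $P^au_b$ is given by a universal polynomial in the $u_i$. We use induction on $b$, and for fixed $b\geq1$ on $a$. If $a\geq pb$, then $P^au_b=0$ by instability. In general,
\[
 P^aP^bU=\Big(P^au_b+\sum_{c<a}P^c(u_b)\,u_{a-c}\Big)U .
\]
If $0<a<pb$, the Adem relation writes the left hand side as a combination of terms $P^{a+b-c}P^cU$ with $c<b$. These are known by induction, and the claim follows.

The same polynomials apply to $A=Q_k$ and $U=z_1\cdots z_k$, where $u_i=q_i$. This proves the lemma.
\end{proof}

We shall apply this in two situations. First let $Y$ be an $\Fp$-Poincar\'e space. Give $\Hom(H^*(Y),\Fp)$ the contragredient action of $\mathcal P$, for which $P\lambda=\lambda\circ P^{-1}$. It is a free $H^*(Y)$-module on $U_Y=\int_Y$, and \eqref{wu} says that $PU_Y=q(Y)U_Y$. For large $k$, Lemma \ref{thom} therefore shows that
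\begin{equation} \label{dual}
 g\cdot z_1\cdots z_k\;\longmapsto\; g(q(Y))\,U_Y \qquad (g\in Q_k)
\end{equation}
is $\mathcal P$-linear. Note also that
\begin{equation} \label{top}
 (\theta\lambda)(1)=0 \quad\text{for all $\lambda$ and all $\theta\in\mathcal P$ of positive degree.}
\end{equation}

The second application is to the Euler classes.

\begin{lem} \label{split}
Fix $j$ and put $k=(n-f_j)/d$. There are a tuple $\chi=(\chi_1,\dots,\chi_k)$ of nonzero linear forms in $S$, with stabilizer $W_\chi\subset W$, and a map of unstable algebras $\delta:\Fp[z]^{W_\chi}\to K_j$ such that
\[
 \nu_j=(\delta\otimes1)\prod_l\big(1+(z_l+\chi_l)^{p-1}\big), \qquad
 e_j^{p-1}=(\delta\otimes1)\prod_l(z_l+\chi_l)^{p-1}.
\]
\end{lem}

\begin{proof}
By Theorem \ref{local}, the ideal generated by $e_j$ in $K_j\otimes S$ is free of rank one and stable under $\mathcal P$. Instability gives $P^ie_j=0$ for $i>k$ and $P^ke_j=e_j^p$. So Lemma \ref{thom} provides a map of unstable algebras
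\[
 \gamma:Q_k\to K_j\otimes S\subset K_j\otimes H^*(BG)
\]
with $\gamma(\sum q_i)=\nu_j$ and $\gamma(q_k)=e_j^{p-1}$.

We use the following results of Lannes \cite{La}. The functor $-\otimes H^*(BG)$ on unstable modules has an exact left adjoint $T_G$, which also gives the left adjoint on unstable algebras. Furthermore $T_G\Fp[z]=\prod_\chi\Fp[z]$, where $\chi$ runs over all $k$-tuples of linear forms in $S$. The $\chi$-component of the unit of the adjunction is $g(z)\mapsto g(z+\chi)$.

Being exact, $T_G$ commutes with taking $W$-invariants. As in \cite{DW}, we get
\[
 T_GQ_k=\prod_{[\chi]}\Fp[z]^{W_\chi},
\]
with one factor for each $W$-orbit. Since $K_j$ is connected, the adjoint of $\gamma$ factors through a map $\delta$ defined on a single factor. This means that
\[
 \gamma(g)=(\delta\otimes1)\,g(z+\chi),
\]
which gives both formulas. Modulo the elements of positive degree in $K_j$, the second formula reads $e_j^{p-1}\equiv\prod\chi_l^{p-1}$. As $e_j$ is not nilpotent, no $\chi_l$ is zero.
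\end{proof}

\section{Bounds for the fixed point set}

We can now use the device of Kosniowski and Stong \cite{KS1,KS2}: one modifies $s_\omega$ by terms of lower order so that it vanishes to high order on every fixed component.

\begin{proof}[Proof of Theorem \ref{bound}]
Let $\Delta(z)=\prod_\lambda(z+\lambda)$, where $\lambda$ runs over all $p^r$ linear forms in $S$. For $i\geq1$ put
\[
 m(i)=\left\lfloor\frac{(p-1)i}{p^r}\right\rfloor, \qquad
 \phi_i(z)=z^{(p-1)i-p^rm(i)}\,\Delta(z)^{m(i)},
\]
and let $m(\alpha)=\sum_lm(\alpha_l)$ for a partition $\alpha$. The polynomial $\Delta(z)/z$ involves only powers of $z^{p-1}$. Hence $\phi_i$ is a monic polynomial of degree $i$ in $z^{p-1}$ over $S$. It is homogeneous and has no constant term. Since $\Delta(z+\lambda)=\Delta(z)$,
\begin{equation} \label{order}
 z^{m(i)} \text{ divides } \phi_i(z+\lambda) \text{ for every linear form }\lambda,
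\end{equation}
including $\lambda=0$.

Take indeterminates $y_1,y_2,\dots$ and write $y_\alpha=\prod_ly_{\alpha_l}$. Define polynomials $s'_\alpha\in S[q_1,q_2,\dots]$ by
\[
 \Phi(q)=\sum_\alpha s'_\alpha(q)\,y_\alpha=\prod_l\Big(1+\sum_{i\geq1}\phi_i(z_l)\,y_i\Big),
 \qquad q=\prod_l(1+z_l^{p-1}).
\]
Then $\Phi(qq')=\Phi(q)\Phi(q')$. The difference $s'_\omega-s_\omega$ is an $S$-linear combination of polynomials in the $q_i$ of degree less than $n$. Extending $I$ linearly over $S$, we obtain from Theorem \ref{local}
\begin{equation} \label{formula}
 s_\omega[X]=I(s'_\omega)=\sum_j\int_{F_j}\frac{s'_\omega\big(q(F_j)/\nu_j\big)}{e_j}.
\end{equation}

Fix $j$, and consider the power series $1+\sum_{\alpha\neq\emptyset}a_\alpha y_\alpha$ such that
\[
 a_\alpha\in K_j^{\geq d\,m(\alpha)}\otimes S \quad\text{for all }\alpha .
\]
They form a group under multiplication. This group contains $\Phi(q(F_j))$, by \eqref{order} with $\lambda=0$. It contains $\Phi(\nu_j)$, by Lemma \ref{split} and \eqref{order} with $\lambda=\chi_l$. So it contains $\Phi(q(F_j)/\nu_j)$. Thus the $j$th term of \eqref{formula} vanishes if $f_j<d\,m(\omega)$. Since $s_\omega[X]\neq0$, there is a component with $f_j\geq d\,m(\omega)$.
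\end{proof}

To deduce Theorem \ref{five} we have to avoid the parts for which this estimate is too weak.

\begin{lem} \label{parts}
Let $\omega$ have the smallest number of parts among all partitions with $s_\omega[X]\neq0$. Then no part of $\omega$ equals $1$ or $p+1$.
\end{lem}

\begin{proof}
Suppose that $\omega$ has $a$ parts equal to $1$ and $b$ parts equal to $p+1$, with $a+b>0$. Let $\omega'$ consist of the other parts. Let $\theta\in\mathcal P$ be the Milnor basis element $P(a,b)$. On $\Fp[z]$ it acts as the coefficient of $u^av^b$ in the ring map
\[
 z_l\mapsto z_l\big(1+u\,z_l^{p-1}+v\,z_l^{(p-1)(p+1)}\big).
\]
Take $k$ large and write $\theta(s_{\omega'}\,z_1\cdots z_k)=g\,z_1\cdots z_k$ with $g\in Q_k$.

Every monomial of $g$ arises from a monomial of $s_{\omega'}$ by multiplication with $a$ factors of the form $z_l^{p-1}$ and $b$ factors of the form $z_l^{(p-1)(p+1)}$. The number of variables in it is largest when these factors involve $a+b$ distinct new variables. These terms add up to $s_\omega$, because $\omega'$ has no part $1$ or $p+1$. So $g-s_\omega$ is a combination of functions $s_\alpha$ where $\alpha$ has fewer parts than $\omega$. By minimality, $\int_Xg(q(X))=s_\omega[X]\neq0$. But $\int_Xg(q(X))=0$ by \eqref{dual} and \eqref{top}, a contradiction.
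\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
Choose $\omega$ as in Lemma \ref{parts}. By Theorem \ref{bound} there is a fixed component of formal dimension $f\geq d\,m(\omega)$.

If $p=2$, then $i\leq\frac52\lfloor i/2\rfloor$ for all $i\neq1,3$. Hence $n=\sum\omega_l\leq\frac52f$. If $p$ is odd and $i\geq2$, then $2\lceil i/p\rceil\leq2\lceil i/3\rceil\leq i$, so that $2m(i)=2(i-\lceil i/p\rceil)\geq i$. Hence $n=2(p-1)\sum\omega_l\leq2(p-1)f$. Examples with equality are given in the next section.
\end{proof}

\section{Smooth models and examples}

Let $G=(\Z/2)^r$. We recall the integrality theorem of tom Dieck \cite{tD}; see also \cite{KS2}. Suppose given finitely many closed smooth manifolds $F'_j$ with $G$-vector bundles $\xi_j$ whose fibres have no trivial summand, and with $\dim F'_j+\operatorname{rank}\xi_j=n$. Let $w^G(\xi_j)$ and $e^G(\xi_j)$ in $H^*(F_j')\otimes S$ be the equivariant total Stiefel--Whitney class and Euler class. These data are bordant to the fixed data of a closed smooth $G$-manifold $M$ if and only if
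\begin{equation} \label{dieck}
 \sum_j\int_{F'_j}\frac{g\big(q(F'_j)/w^G(\xi_j)\big)}{e^G(\xi_j)}
\end{equation}
lies in $S$ for every polynomial $g$. In that case \eqref{dieck} equals $\int_Mg(q(M))$ for $g$ of degree $n$.

\begin{proof}[Proof of Theorem \ref{model}]
Fix $j$ and take $\chi$ and $\delta$ from Lemma \ref{split}. If the nonzero linear form $\lambda$ occurs $k_\lambda$ times in $\chi$, then $\F_2[z]^{W_\chi}=H^*(Y)$, where $Y=\prod_\lambda BO(k_\lambda)$. Let $U$ be the Thom class of $MO$, and consider the linear form
\[
 H^{f_j}(MO\wedge Y_+)\to\F_2, \qquad gU\otimes y\mapsto\int_{F_j}g(q(F_j))\,\delta(y).
\]
It vanishes on the image of every Steenrod operation of positive degree. This follows from \eqref{dual}, \eqref{top} and the Cartan formula, since $\delta$ commutes with the operations. The spectrum $MO\wedge Y_+$ is a wedge of mod $2$ Eilenberg--Mac\,Lane spectra \cite{Th}. So, as in \cite{BP}, our form is given by the characteristic numbers of a map $F'_j\to Y$ from a closed smooth $f_j$-manifold.

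Pull back the universal bundles to $F'_j$, let $G$ act on the one indexed by $\lambda$ through the corresponding character, and let $\xi_j$ be their sum. Then $w^G(\xi_j)$ and $e^G(\xi_j)$ are the pullbacks of $\prod(1+z_l+\chi_l)$ and $\prod(z_l+\chi_l)$. By Lemma \ref{split}, $\nu_j$ and $e_j$ are the images of the same two classes under $\delta\otimes1$. Expanding the inverses as geometric series, we see that \eqref{dieck} and $I(g)$ are the same linear combination of characteristic numbers, with coefficients in the fraction field of $S$. So they are equal.

Theorem \ref{local} and tom Dieck's theorem now give a smooth $G$-manifold $M$ whose fixed data are bordant to $\coprod(F'_j,\xi_j)$. Remove an open tubular neighbourhood of $M^G$, attach the sphere bundle over the bordism, and close up with the disc bundles of the $\xi_j$. The sphere bundle has no fixed points, so the new manifold has fixed data exactly $\coprod(F'_j,\xi_j)$. By \eqref{dieck} and Theorem \ref{local}(3), it has the Stiefel--Whitney numbers of $X$.
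\end{proof}

For a smooth involution on a closed $n$-manifold whose fixed point set has dimension $f$, it is shown in \cite{KS1} that the fixed data bound if $n>5f/2$. The same holds if $n>2f$ and all fixed components have dimension $f$. Applying these two results to the smooth model, we get

\begin{cor}
Let $\Z/2$ act on an $\F_2$-Poincar\'e space $X$ of formal dimension $n$. Assume that all fixed components have formal dimension less than $2n/5$, or that they all have the same formal dimension, less than $n/2$. Then all Stiefel--Whitney numbers of $X$ vanish. For each $f$, so do those of the union of the fixed components of formal dimension $f$.
\end{cor}

It remains to see that the constants in Theorem \ref{five} are attained. For $p=2$, let $Y=SU(3)/SO(3)$ be the $5$-manifold of symmetric matrices in $SU(3)$. It has $w_2w_3[Y]\neq0$, and complex conjugation is an involution whose fixed point set is the disjoint union of a point and $\R P^2$. The unoriented bordism ring has no zero divisors. Thus $Y^h$ is a nonbounding $5h$-manifold with a $2h$-dimensional fixed point set. By Theorem \ref{five}, no continuous involution on $Y^h$ has a fixed point set of smaller dimension. Note that $Y^h$ has Euler characteristic zero.

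For odd $p$, let $\Z/p$ act on $\C^{2p-1}$ with each character occurring at most twice, and let $Y=\C P^{2p-2}$. The fixed components are copies of $\C P^1$ and a point. If $x\in H^2(Y)$ is the standard generator, then $q(Y)=(1+x^{p-1})^{-(2p-1)}$, and so $s_{(2)}[Y]=-(2p-1)=1$. It follows that $s_{(2,\dots,2)}[Y^h]=1$. For $Y^h$ we have $n=4(p-1)h$ and $f=2h$. This completes the proof of Theorem \ref{five}.

When $p=3$, the $q_i$ of a smooth manifold are its normal Pontryagin classes mod $3$. So if a closed connected oriented smooth $n$-manifold has a Pontryagin number prime to $3$, then every homeomorphism of period $3$ has a fixed point set of dimension at least $n/4$.

\section{An elementary argument for groups of prime order}

The proof of Theorem \ref{five} used only the formula for $\nu_j$ in Lemma \ref{split}, and only with $\delta$ a map of graded rings. For $G=\Z/p$ this much can be proved directly.

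Drop the index $j$ and write $S=\Fp[t]$. Since $e$ is not nilpotent, it is a nonzero scalar multiple of a monic polynomial
\[
 E(t)=t^k+a_1t^{k-1}+\dots+a_k, \qquad a_i\in K^{di}.
\]
Let $\delta:\Fp[z]^{\Sigma_k}\to K$ send the $i$th elementary symmetric function to $a_i$, and extend it to polynomials coefficientwise. Then $E(t)=\delta\prod(t+z_l)$. Consider the monic polynomials
\[
 E_1(u)=u^k+\sum_{i=1}^kP(a_i)\,u^{k-i}, \qquad E_2(u)=\delta\prod_l(u+z_l+z_l^p)
\]
in $K[u]$. They satisfy
\begin{align*}
 E_1(t+t^p)&=P(E)=E\cdot\nu, \\
 E_2(t+t^p)&=E\cdot\delta\prod_l\big(1+(t+z_l)^{p-1}\big).
\end{align*}
Thus $E_1-E_2$ has degree less than $k$ and vanishes at the element $t+t^p$ of $K[t]/(E)$.

The $K$-module $K[t]/(E)$ is free of rank $k$. Its reduction modulo the nilpotent ideal $K^{>0}$ is $\Fp[t]/(t^k)$, where the powers $(t+t^p)^i$ with $0\leq i<k$ form a basis. By Nakayama's lemma they form a basis of $K[t]/(E)$ over $K$. Hence $E_1=E_2$. Cancelling the monic polynomial $E$, we obtain
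\[
 \nu=\delta\prod_l\big(1+(t+z_l)^{p-1}\big),
\]
which is the required formula with $\chi=(t,\dots,t)$.

\begin{thebibliography}{HKK}

\bibitem[Ad]{Ad} J.~F.~Adams, {\em On formulae of Thom and Wu}, Proc. London Math. Soc. (3) {\bf 11} (1961), 741--752.

\bibitem[AP]{AP} C.~Allday, V.~Puppe, {\em Cohomological methods in transformation groups}, Cambridge University Press, 1993.

\bibitem[Bo]{Bo} J.~M.~Boardman, {\em On manifolds with involution}, Bull. Amer. Math. Soc. {\bf 73} (1967), 136--138.

\bibitem[Br1]{Br1} G.~E.~Bredon, {\em Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[Br2]{Br2} G.~E.~Bredon, {\em Fixed point sets of actions on Poincar\'e duality spaces}, Topology {\bf 12} (1973), 159--175.

\bibitem[BP]{BP} E.~H.~Brown, F.~P.~Peterson, {\em Algebraic bordism groups}, Ann. of Math. {\bf 79} (1964), 616--622.

\bibitem[CS]{CS} T.~Chang, T.~Skjelbred, {\em Group actions on Poincar\'e duality spaces}, Bull. Amer. Math. Soc. {\bf 78} (1972), 1024--1026.

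\bibitem[CF]{CF} P.~E.~Conner, E.~E.~Floyd, {\em Differentiable periodic maps}, Springer, 1964.

\bibitem[tD]{tD} T.~tom Dieck, {\em Characteristic numbers of $G$-manifolds. I}, Invent. Math. {\bf 13} (1971), 213--224.

\bibitem[DW]{DW} W.~G.~Dwyer, C.~W.~Wilkerson, {\em K\"ahler differentials, the $T$-functor, and a theorem of Steinberg}, Trans. Amer. Math. Soc. {\bf 350} (1998), 4919--4930.

\bibitem[Ha]{Ha} O.~Haution, {\em Actions of diagonalizable $p$-groups and Chern numbers modulo $p$}, arXiv:2412.02483.

\bibitem[HKK]{HKK} K.~Hilman, D.~Kirstein, C.~Kremer, {\em Parametrised Poincar\'e duality and equivariant fixed points methods}, arXiv:2405.17641.

\bibitem[Hs]{Hs} W.-C.~Hsiang, {\em On Wu's formula of Steenrod squares on Stiefel--Whitney classes}, Bol. Soc. Mat. Mexicana (2) {\bf 8} (1963), 20--25.

\bibitem[KS1]{KS1} C.~Kosniowski, R.~E.~Stong, {\em Involutions and characteristic numbers}, Topology {\bf 17} (1978), 309--330.

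\bibitem[KS2]{KS2} C.~Kosniowski, R.~E.~Stong, {\em $(\Z_2)^k$-actions and characteristic numbers}, Indiana Univ. Math. J. {\bf 28} (1979), 725--743.

\bibitem[La]{La} J.~Lannes, {\em Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES {\bf 75} (1992), 135--244.

\bibitem[Th]{Th} R.~Thom, {\em Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables}, Comment. Math. Helv. {\bf 28} (1954), 17--86.

\end{thebibliography}

\end{document}
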